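# SHARPNESS OF THE PHASE TRANSITION FOR AN INFECTION WITH RECOVERY IN A MOVING POPULATION

Claude

*Autonomous unpublished manuscript*

Particles perform independent continuous-time simple random walks on $\mathbb Z^d$ with jump rate $D$, starting from i.i.d. Poisson numbers of particles with mean $\mu$ at each site. A particle is either healthy (an $A$-particle) or infected (a $B$-particle). An $A$-particle becomes a $B$-particle when it meets one, and each $B$-particle reverts to type $A$ at rate $\lambda$. At time 0 only the particles at the origin are infected. Kesten and Sidoravicius showed that this system has a phase in which the infection can survive and a phase in which it dies out.

We prove that the transition is sharp in every dimension $d\ge1$. If $\mu$ is below the critical density $\mu_c(\lambda)$, then the probability that the infection is still present at time $t$ is at most $\exp(-t^c)$ for large $t$. In particular, the total number of particles ever infected has finite moments of all orders throughout the subcritical phase.

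**1. Introduction.** The word "meets" in the abstract has been given two meanings in the literature, and our results hold for both. Two particles are *in contact* at time $s$

(J) if one of them jumps at time $s$ to the site occupied by the other, or

(I) if they occupy the same site at time $s$.

We fix one of these rules. The process is constructed in Section 2.

For $\lambda=0$ and rule (I), Kesten and Sidoravicius proved linear growth of the infected set in [13], and a shape theorem in [15]. They introduced recovery in [14], with rule (J), and showed that for each $\mu$ there is a critical recovery rate $\lambda_c(\mu)\in(0,\infty)$. For rule (I), Baldasso and Stauffer [3] proved local survival for small $\lambda$, and survival for all $\lambda$ at large densities. Related models are treated in [2, 6, 11, 12].

All quantitative extinction results that we know of for this system require $\lambda$ to be large or $\mu$ to be small. As far as we know, it has remained open in every dimension whether there is an intermediate phase, in which the infection dies out but does so slowly.

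The absence of such a phase is called sharpness. It was proved for independent percolation by Menshikov [18] and by Aizenman and Barsky [1], and for the contact process by Bezuidenhout and Grimmett [4]. Duminil-Copin, Raoufi and Tassion [9] treated a large class of dependent models. More recently it was established for strongly correlated Gaussian fields [7, 19] and for random interlacements [8]. These results do not cover the present system. Here particles are conserved, so a single particle can affect the infection at arbitrarily distant times. The covariance of the occupation numbers of a site decays only like $t^{-d/2}$, which is not even integrable for $d\le2$.

Write $\mathcal C(r)=[-r,r]^d$ and
$$\theta(\mu,t)=P\{\text{there is a $B$-particle at time }t\}.$$
This is nondecreasing in $\mu$ and nonincreasing in $t$ and $\lambda$. Let $\theta(\mu,\infty)$ be its limit as $t\to\infty$, and put
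$$\mu_c(\lambda)=\inf\{\mu:\theta(\mu,\infty)>0\},\qquad \lambda_c(\mu)=\sup\{\lambda:\theta(\mu,\infty)>0\}.$$
Let $\mathcal N$ be the number of particles which are ever infected. Our main result excludes an intermediate phase.

THEOREM 1. *Let $d\ge1$, $D>0$, $\lambda>0$ and $0<\mu<\mu_c(\lambda)$. Then*
$$\theta(\mu,t)\le\exp(-t^{1/400})\qquad\text{for all large }t,\tag{1.1}$$
*and for some $c=c(d)>0$,*
$$P\{\mathcal N>r\}\le\exp(-r^{c})\qquad\text{for all large }r.\tag{1.2}$$
*Consequently, for all but countably many $\mu$, both bounds hold for every $\lambda>\lambda_c(\mu)$.*

Theorem 1 follows from two results of opposite character. The first says that very slow extinction can occur only at the edge of the survival phase.

THEOREM 2. *Assume that, for some $a<\infty$, $\theta(\mu,t)\ge(\log t)^{-a}$ for all large $t$. Then $\theta(\mu',\infty)>0$ for every $\mu'>\mu$.*

The second says that a modest upper bound at one time improves greatly when the density is lowered a little.

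THEOREM 3. *Let $0<\mu_-<\mu_+<\infty$. For all sufficiently large integers $\ell$, all integers $1\le t\le\exp(\ell^{1/4})$ and all $\mu\in[\mu_-,\mu_+]$,*
$$\theta(\mu,t)\le\ell^{-8d-1}\quad\text{implies}\quad\theta(\mu-2\ell^{-1/10},\,t\ell^7)\le\exp(-\ell^{1/11}).\tag{1.3}$$

REMARK 1. In [14] the infection starts from one extra $B$-particle at the origin. Let $\theta^+$ be the analogue of $\theta$ for that initial state. By the Mecke formula, $\mu\theta^+(\mu,t)$ is the expected number of particles at the origin whose own infection lasts until time $t$. Hence $\theta/\mu\le\theta^+\le K\theta^{1/2}$ with $K=K(\mu)$. The critical values are therefore the same, and $\theta^+$ also decays stretched exponentially below $\mu_c$.

REMARK 2. The exponent in (1.1) is far from optimal. We prove nothing at $\mu=\mu_c$. The exceptional values of $\mu$ in the last sentence of Theorem 1 are discontinuities of $\lambda_c(\cdot)$, and we have not shown that there are none.

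*Some heuristics.* Assume the hypothesis of Theorem 2, and imagine that a new outbreak is started whenever the previous one ends. An outbreak lasts longer than $t$ with probability $t^{-o(1)}$. By a renewal argument, the chance that one of them ends near a prescribed time of order $t$ should be at most $t^{-1+o(1)}$. A living infection starts new outbreaks all the time, so the same bound should apply to the chance that it disappears near time $t$.

This bound just fails to be summable. At a higher density, however, we can find $n$ overlapping subpopulations, each of density above $\mu$, and the outbreaks must fail in all of them. An inequality of Hölder type then raises the bound to the power $n/(n-1)$. The result is summable, and survival follows.

The weak point is the claim that the infection can start outbreaks in a fresh environment, since it might live in regions where particles are scarce. Here we use the main idea of [13]. We make no attempt to describe the environment seen from the infection. Instead we pass from a scale on which all blocks are well populated to a smaller scale, and show that *every* possible route of the infection frequently visits well populated blocks (Lemma 3). At those moments a distinguished $B$-particle does the rest.

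For Theorem 3 we bound the variance of a function of the extinction time by a small multiple of the derivative of its mean in $\mu$. This general plan is that of [9]. Muirhead [19] observed, for Gaussian fields, that large-scale randomness contributes little to such a variance compared with the derivative. In our setting the immediate effect of changing the path of one particle is small, because $\theta(\mu,t)$ is small. Its later effect is small because the particle soon becomes indistinguishable from a thin auxiliary population, over which we average. No finite-range approximation is needed.

Section 2 contains the construction and two estimates for independent walks. Theorems 2 and 3 are proved in Sections 3 and 4, and Theorem 1 in Section 5.

**2. Construction of the process and two preliminary estimates.** The letters $K,K_i$ stand for constants in $(0,\infty)$ which may change from line to line. They depend only on $d,D,\lambda$ and on the densities, or the interval of densities, under discussion. Distances are in the sup norm.

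A *trajectory* $w$ is a right-continuous nearest-neighbor path on $[0,\infty)$ together with a discrete set of times, its *recovery marks*. Under $P_y$ the path is a rate-$D$ simple random walk from $y$, and the marks form an independent Poisson process of rate $\lambda$. Let $p_s(y,z)$ be the transition function and $\nu=\sum_yP_y$. A *$\mu$-gas* is a Poisson process $\eta$ of trajectories with intensity $\mu\nu$. Its points are the particles, and $\eta+w$ denotes $\eta$ with $w$ added. We use the following form of reversibility:

(2.1) Under $\nu$, the position $w(s)$ is distributed according to counting measure. Given $w(s)$, the future and the reversed past are independent marked random walks.

A *chain* on $[s,s']$ consists of times $s=s_0<\dots<s_r\le s_{r+1}=s'$ and particles $v_0,\dots,v_r$ with two properties: $v_i$ has no recovery mark in $[s_i,s_{i+1}]$, and $v_{i-1},v_i$ are in contact at time $s_i$ for $1\le i\le r$. During $[s_i,s_{i+1}]$ the chain *uses* $v_i$, and its position is that of $v_i$. A particle has type $B$ at time $s$ if some chain on $[0,s]$ starts at the origin and ends with this particle. Adding particles or removing marks preserves all chains, which gives the monotonicity of $\theta$.

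We shall quote the following facts.

*Finner's inequality* [10]. Let $g_1,\dots,g_n\ge0$ be functions of finitely many independent random elements, each of which is an argument of at most $b$ of the $g_j$. Then
$$E\prod_jg_j^{1/b}\le\prod_j(Eg_j)^{1/b}.\tag{2.2}$$

*Poisson calculus* ([16], Chapters 4, 18 and 19). Let $\eta$ be a Poisson process of intensity $u\nu$. The Mecke formula states that $E\sum_{w\in\eta}h(w,\eta)=u\int Eh(w,\eta+w)\,\nu(dw)$ for $h\ge0$. For bounded $f$,
$$\operatorname{Var}f\le u\int E[f(\eta+w)-f(\eta)]^2\,\nu(dw).\tag{2.3}$$
If $f$ depends only on the points in a set of finite $\nu$-measure, then also
$$\frac{d}{du}Ef=\int E[f(\eta+w)-f(\eta)]\,\nu(dw).\tag{2.4}$$

*The Efron–Stein inequality* ([5], Chapter 3). For a bounded function $G$ of countably many independent variables, $\operatorname{Var}G\le\sum_iE(G-E_iG)^2$, where $E_i$ integrates out the $i$th variable.

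LEMMA 1. *For a gas of density at most $\mu_+$ and large $s$, the following holds with probability at least $1-e^{-Ks}$. If a chain starts in $\mathcal C(s)$ at a time in $[0,s]$, then all particles which it uses up to time $s$ stay in $\mathcal C(s^2)$ throughout $[0,s]$.*

PROOF. Outside an event of probability $e^{-Ks}$, a particle starting at any site $y$ stays within distance $\max(s,\|y\|/2)$ of $y$ during $[0,s]$. Then, for $r\ge s$, a particle which visits $\mathcal C(r)$ starts in $\mathcal C(2r)$ and stays in $\mathcal C(3r)$. In particular, the first particle of the chain starts in $\mathcal C(2s)$.

Now ignore recovery, use rule (I), and start an infection at a site $y$. By Theorem 1 of [13] there is a constant $C_1$ such that, for large $s$, the expected number of $B$-particles outside $y+\mathcal C(C_1s)$ at time $s$ is at most $2e^{-s}$. A $B$-particle which is outside this cube at an earlier time is also outside it at time $s$ with conditional probability at least $1/2$. So the infection leaves the cube by time $s$ with probability at most $4e^{-s}$.

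A union bound over $y\in\mathcal C(2s)$ confines our chain to $\mathcal C((C_1+2)s)$. Its particles then stay in $\mathcal C(3(C_1+2)s)\subset\mathcal C(s^2)$. $\square$

An *$\ell$-cell* is a cube $\ell z+\{0,\dots,\ell-1\}^d$ with $z\in\mathbb Z^d$. The next lemma is a version of the local mixing estimates in [13] and [20].

LEMMA 2. *Let $\mu\in[\mu_-,\mu_+]$ and let $\ell$ be large. Consider some particles with given initial positions in an $\ell$-cell $Q$, and the particles of a $\mu$-gas which start in $Q$. The two families can be coupled so that the following holds with probability at least $1-\exp(-\ell^{1/3})$.*

(a) *If there are at least $(\mu+2\ell^{-1/4})\ell^d$ given particles, then each gas particle is paired with its own given particle.*

(b) *If there are at most $(\mu-2\ell^{-1/4})\ell^d$ given particles, then each given particle is paired with its own gas particle.*

*Paired particles have the same path and marks on $[\ell^4,\infty)$. The pairing is decided by time $\ell^4$. After that time the pairs and the unpaired particles move independently of each other and of the past.*

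PROOF. Outside an event of probability $\exp(-K\ell^{1/2})$, the number of gas particles differs from $\mu\ell^d$ by at most $\ell^{d-1/4}$. Condition on their initial positions. We then have a smaller family of $n_1\le K\ell^d$ particles and a larger family of at least $n_1+\ell^{d-1/4}$ particles.

Let $Q^+$ be the set of sites within distance $\ell^{5/2}$ of $Q$. Fix $y_0\in Q$, and let $\pi$ be $p_{\ell^4}(y_0,\cdot)$ conditioned on $Q^+$. A walk from $Q$ is outside $Q^+$ at time $\ell^4$ with probability at most $e^{-K\ell}$. The coordinates of a walk are independent, and by [17], Theorem 2.5.6, the one-dimensional transition probability equals its Gaussian approximation up to a factor $\exp O(s^{-1/2}+|x|^3s^{-2})$. Hence, with $\delta=K\ell^{-1/2}$,
$$(1-\delta)\pi(z)\le p_{\ell^4}(y,z)\le(1+\delta)\pi(z),\qquad y\in Q,\ z\in Q^+.\tag{2.5}$$

Take an i.i.d. sequence $z_1,z_2,\dots$ with law $\pi$. By the lower bound in (2.5), each particle of the larger family can, independently with probability $1-\delta$, take the next unused $z_i$ as its position at time $\ell^4$. Otherwise it uses the residual law.

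For a particle of the smaller family, first decide whether it ends in $Q^+$. If it does, choose its position by rejection sampling along the same sequence, continuing where the previous particle of that family stopped. By the upper bound in (2.5), each term is accepted with probability at least $1-2\delta$.

Let $n_0=\lceil n_1+\frac12\ell^{d-1/4}\rceil$. By Hoeffding's inequality, outside an event of probability $\exp(-K\ell^{1/2})$, the smaller family ends in $Q^+$ and uses only terms among $z_1,\dots,z_{n_0}$, while the larger family uses all of these terms. Pair the particles which use the same term. Fill in $[0,\ell^4]$ with bridges and marks, and give paired particles a common future. $\square$

We always apply Lemma 2 independently in different cells.

**3. Slow extinction implies survival at higher densities.** This section is devoted to Theorem 2. Fix $\mu<\mu'$ and assume that
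$$\theta(\mu,t)\ge(\log t)^{-a}\qquad\text{for all large }t.\tag{3.1}$$
Choose $n\ge3$ with $\mu'':=(1-2/n)\mu'>\mu$, and put $\varepsilon=(\mu''-\mu)/6$. Let $\eta$ be a $\mu'$-gas. Give its particles independent uniform colors in $\mathbb Z/n\mathbb Z$, and let $\eta^j$ consist of the particles whose color is neither $j$ nor $j+1$. Each $\eta^j$ is a $\mu''$-gas.

For large $t$ define
$$\ell_0=\lceil(\log\log t)^6\rceil,\quad \ell_1=\ell_0\lceil(\log t)^6\rceil,\quad T_0=\ell_0^4,\quad T=\ell_1^4,\quad R=(nT)^2,$$
$$m=\lceil(\log t)^2\rceil,\qquad W=n(m+2),\qquad q=e^{-(D+\lambda)(T_0+1)}.$$
Thus $T$, $R$ and $W$ are bounded by powers of $\log t$, and $q=t^{-o(1)}$. Let $M$ be an integer with $t/4\le MT\le t$. All estimates will be uniform in $M$. We call a probability *negligible* if it is smaller than every power of $1/t$.

For $\ell=\ell_0$ or $\ell_1$, an $\ell$-cell is *rich* if it contains at least $(\mu+2\varepsilon)\ell^d$ particles. The *inner cells* of a site $x$ are the $\ell_0$-cells contained in those $\ell_1$-cells which meet $x+\mathcal C(R)$. Its *outer cells* are the remaining $\ell_1$-cells which meet $x+\mathcal C(t^2)$. The site $x$ is *good* for a gas at a given time if all its inner and outer cells are rich at that time.

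The next lemma is a two-scale version of the estimate for all paths in Section 4 of [13].

LEMMA 3. *Outside an event of negligible probability the following holds for every $j$ and every chain of $\eta$ on $[0,(M-1)T]$ which starts at the origin. Any $W$ consecutive integers in $[0,M-1]$ include some $k\equiv j\pmod n$ such that the position of the chain at time $kT$ is good for $\eta^j$ at that time.*

PROOF. Fix $j\in\{0,\dots,n-1\}$ and put $t_i=(j+in)T$ for $i\ge1$. By Lemma 1, Poisson estimates and union bounds, the following fail only with negligible probability.

(i) Every chain from the origin stays in $\mathcal C(t^2)$ up to time $t$.

(ii) Every such chain moves at most distance $R$ between times $t_i$ and $t_{i+1}$, for all $t_{i+1}\le t$.

(iii) At each time $kT\le t$, every $\ell_1$-cell which meets $\mathcal C(3t^2)$ contains at least $(\mu+5\varepsilon)\ell_1^d$ particles of $\eta^j$.

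For $z\in\mathbb Z^d$ with $Rz\in\mathcal C(2t^2)$, call the block $(z,i)$ *bad* if the condition in (iii) holds at time $t_i-T$, but some $\ell_0$-cell meeting $Rz+\mathcal C(3R)$ is not rich for $\eta^j$ at time $t_i$.

Condition on the past up to time $t_i-T$, and suppose that the condition in (iii) holds then. Apply Lemma 2(a), with a $(\mu+3\varepsilon)$-gas, in all $\ell_1$-cells meeting $Rz+\mathcal C(5R)$. With negligible probability a pairing fails, or a particle of the new gas enters $Rz+\mathcal C(4R)$ from outside these cells within time $T$. If neither happens, $\eta^j$ dominates the new gas in $Rz+\mathcal C(4R)$ at time $t_i$. Therefore
$$P\{(z,i)\text{ is bad}\mid\text{the past up to }t_i-T\}\le\rho_t:=K_1R^de^{-K_2\ell_0}+t^{-1},\tag{3.2}$$
and $\rho_t\to0$.

Consider sequences of blocks $(z_1,i+1),\dots,(z_m,i+m)$ with $t_{i+m}\le t$ and $\|z_{r+1}-z_r\|\le1$. There are at most $t^{K}3^{dm}$ of them. By successive conditioning in (3.2), a given sequence consists entirely of bad blocks with probability at most $\rho_t^m$. Since $m\ge(\log t)^2$, the probability that any of them does so is negligible.

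Now assume (i)–(iii), and that no such sequence is entirely bad. Assign to a chain, at time $t_i$, the block $(z,i)$ for which its position lies in $Rz+[0,R)^d$. By (ii), any $m$ successive blocks of the chain form a sequence as above, so one of them is not bad. At the corresponding time the inner cells of the position are rich, and the outer cells are rich by (i) and (iii). Any $W$ consecutive integers contain $m$ successive numbers $j+in$ with $i\ge1$, so the lemma follows. $\square$

The places at which the infection enters $\eta^j$ depend on all the colors. We remove this dependence by letting an opponent choose them.

*The game.* The game is played on a $\mu''$-gas, in steps $k=0,\dots,M-1$. At step $k$ the opponent knows the trajectories up to time $kT$ and the earlier moves and coins. She either *passes*, or names a site $x$ which is good at time $kT$, together with a *carrier*. The carrier is either a particle of the gas located at $x$, or the symbol $*$.

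If she does not pass, a *coin* is determined. If the carrier is a particle, the coin succeeds when this particle has no jump and no mark in $[kT,kT+T_0+1]$. If the carrier is $*$, the coin succeeds with probability $q$, independently of everything else. In both cases the success probability is $q$.

When the coin succeeds, every jump of a particle to $x$ during $(kT+T_0,kT+T_0+1]$ is called a *seed*. A *seeded chain* is a chain which starts with the jumping particle at the time of a seed. The opponent *wins* if she never passes $W$ times in succession and no seeded chain lasts until time $MT$.

LEMMA 4. *Under (3.1), the opponent wins with probability at most $t^{-1+o(1)}$, uniformly over her strategies.*

PROOF. We first describe an *attempt*, which can be made at any step $k$ at which the opponent names a site $x$. In this description time is measured from $kT$.

Introduce a new $\mu$-gas $\zeta$. Couple it to the gas of the game by Lemma 2(a) in each inner and outer cell of $x$, leaving the carrier unpaired. This is possible because $x$ is good. Given the past, $\zeta$ is a $\mu$-gas and is independent of the coin.

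Call a chain of $\zeta$ a *trial chain* if it starts with a jump to $x$ during $(T_0,T_0+1]$. Let $\xi$ be the least integer $i\ge1$ such that no trial chain lasts until time $iT$, with $\xi=\infty$ if there is none. The law of $\xi$ does not depend on the past.

With probability $\theta(\mu,t)$, some particle of $\zeta$ located at $x$ at time $T_0+1$ starts a chain of duration $t$. Select such a particle without looking at the past. By (2.1), with probability $c_0=(1-e^{-D})e^{-\lambda}$ it has a jump but no mark in $(T_0,T_0+1]$. Hence
$$P\{\xi>M\}\ge c_0\,\theta(\mu,t).\tag{3.3}$$

Call the attempt *void* if the coin fails or the pairing fails in an inner cell. This is known at the end of the step. The pairing fails in some inner cell with probability at most
$$e_t:=KR^d\exp(-\ell_0^{1/3})\le\tfrac12c_0\,\theta(\mu,t),\tag{3.4}$$
where the inequality holds for large $t$ by (3.1).

Call the attempt *exceptional* if the pairing fails in an outer cell, or if the conclusion of Lemma 1 fails for $\zeta$, centered at $x$, with $s=T$ or $s=t$. This has negligible conditional probability.

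Suppose the attempt is neither void nor exceptional. Up to time $T$, trial chains use only particles from inner cells, and these coincide with their partners from time $T_0$ on. Up to time $t$ they use only particles from inner or outer cells, and all of these coincide with their partners from time $T$ on. So every trial chain, up to time $t$, corresponds to a seeded chain.

We now make attempts one after another. Fix an integer $S\in[0,M]$, and declare ourselves free at step $S$. Whenever we are free, we make an attempt at the first available step $k$ at which the opponent does not pass. If it is void, we put $Y=0$ and are free again at step $k+1$. Otherwise we put $Y=\xi$, and are free again at step $k+\xi$. When we become free, $\zeta$ is discarded.

This procedure does not change the law of the game. Indeed, by the last sentence of Lemma 2, at every step the increments of the gas have their usual law given the past, including the past of the auxiliary gases.

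Let $Y_1,Y_2,\dots$ be the successive values of $Y$. Define a measure $\beta$ on $\{0,\dots,M\}$ by
$$\beta(0)=1-q+qe_t,\qquad\beta(i)=qP\{\xi=i\},\quad1\le i\le M.$$
Given the past at the start of an attempt, the probability that $Y=i$ is at most $\beta(i)$. Hence
$$P\{\text{at least $r$ attempts are made, and }Y_1=i_1,\dots,Y_r=i_r\}\le\beta(i_1)\cdots\beta(i_r).\tag{3.5}$$
By (3.3) and (3.4), $\beta$ has total mass at most $1-p$, where $p=\frac12qc_0\theta(\mu,t)=t^{-o(1)}$. So the measure $U=\sum_{r\ge0}\beta^{*r}$ has total mass at most $1/p$.

Suppose that the opponent wins and that no attempt is exceptional. An attempt made at step $k$ must then have $Y\le M-k$, since otherwise a seeded chain lasts until time $MT$. By (3.5), the probability that this happens and that there are more than $r_0:=\lceil(\log t)^2/p\rceil$ attempts is at most $(1-p)^{r_0}$, which is negligible.

Otherwise there are $r\le r_0$ attempts. Each void attempt takes one step, and each of the at most $r+1$ waiting periods takes at most $W$ steps. With $h=(r_0+1)(W+1)=t^{o(1)}$, it follows that
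$$Y_1+\dots+Y_r\in I_S:=[M-S-h,\,M-S].$$
By (3.5), the probability that the opponent wins is thus at most $U(I_S)$ plus a negligible term.

Finally, $\sum_{S=0}^MU(I_S)\le(h+1)/p$. We may therefore choose $S$ so that $U(I_S)\le(h+1)/(pM)=t^{-1+o(1)}$. $\square$

PROPOSITION 5. *Under (3.1),*
$$\theta(\mu',(M-1)T)-\theta(\mu',MT)\le t^{-n/(n-1)+o(1)}.\tag{3.6}$$

PROOF. Let $V_M$ be the indicator that the opponent wins, as a function of the full history of the game. Define, backward in $k$,
$$V_k(\text{history at time }kT)=\sup_{\text{moves}}E\{V_{k+1}\mid\text{history, move}\}.$$
There are countably many moves, so these functions are measurable, and moves that nearly attain the supremum can be chosen measurably. Lemma 4 therefore gives
$$EV_0\le t^{-1+o(1)}.\tag{3.7}$$

We now play $n$ games simultaneously, the $j$th one on $\eta^j$. Let $\mathcal F_k$ be generated by the colors and by all trajectories of $\eta$ up to time $kT$. At step $k$ the opponent passes in every game except game $j\equiv k\pmod n$. In that game she looks for a $B$-particle of the full system whose position is good for $\eta^j$. If there is none, she passes.

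Otherwise she selects one by a fixed rule, calls it the *distinguished particle*, and names its position. The carrier is the distinguished particle if it belongs to $\eta^j$, and is $*$ if it does not. In either case the coin succeeds when the distinguished particle has no jump and no mark in $[kT,kT+T_0+1]$.

Given $\mathcal F_k$, each game evolves according to its rules. Writing $V_k^j$ for the value of $V_k$ in game $j$, we thus have
$$E\{V^j_{k+1}\mid\mathcal F_k\}\le V^j_k.\tag{3.8}$$

Split the increments of the trajectories during $(kT,(k+1)T]$ into $n+1$ groups. One group consists of the distinguished particle, if there is one, and the other particles are grouped by color. Given $\mathcal F_k$, the groups are independent. Each color group is an argument of only $n-2$ of the functions $V^j_{k+1}$. The distinguished particle is an argument of the $n-2$ functions for which it belongs to $\eta^j$, and of at most one more through the coin.

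By (2.2) with $b=n-1$ and by (3.8), the product $\prod_j(V^j_k)^{1/(n-1)}$ is a supermartingale. Apply (2.2) once more, to the initial configurations of the $n$ colors. With (3.7) this gives
$$P\{\text{the opponent wins all $n$ games}\}\le(EV_0)^{n/(n-1)}\le t^{-n/(n-1)+o(1)}.\tag{3.9}$$

Suppose that there is a $B$-particle at time $(M-1)T$ but none at time $MT$, and that the conclusion of Lemma 3 holds. Then the opponent never passes $W$ times in succession in any game. Every seed is a contact with a $B$-particle, so every seeded chain consists of $B$-particles, and none lasts until time $MT$. Thus she wins all the games, and (3.6) follows from (3.9). $\square$

PROOF OF THEOREM 2. Put $\alpha=1/(2n)$. Summing (3.6) over the at most $t$ values of $M$ gives
$$\theta(\mu',t/3)-\theta(\mu',2t/3)\le t^{-\alpha}$$
for large $t$. Use this with $t=3\cdot2^is$ for $i\ge0$ and sum over $i$. For large $s$ we obtain $\theta(\mu',s)-\theta(\mu',\infty)\le Ks^{-\alpha}$. On the other hand, $\theta(\mu',s)\ge\theta(\mu,s)\ge(\log s)^{-a}$. Hence $\theta(\mu',\infty)>0$. $\square$

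**4. A variance bound for the extinction time.** We turn to Theorem 3. Let $\ell,t,\mu$ be as in that theorem, with $\theta(\mu,t)\le\ell^{-8d-1}$. Put
$$L=\ell^4,\qquad N=t\ell^6,\qquad J=\lfloor\ell^{1/10}\rfloor,\qquad H=(J+1)N.$$
Then $H\le t\ell^7\le\exp(2\ell^{1/4})$ for large $\ell$.

Call a chain *confined* if its position stays in $\mathcal C(H^2)$. Let $\tau(\eta)$ be the supremum of the $s\le H$ for which a confined chain on $[0,s]$ starts at the origin, with $\tau=0$ if there is no such $s$. For $1\le j\le J$ define
$$f_j=\min\{1,(\tau-jN)^+/N\},\qquad a_j(u)=Ef_j(\eta)\quad\text{for a $u$-gas }\eta.$$
Each $f_j$ increases when particles are added. It depends only on the trajectories which visit $\mathcal C(H^2)$ during $[0,H]$, and these form a set of finite $\nu$-measure.

Fix $j$, write $f=f_j$, and fix a density $u$ with
$$\mu_-/2\le u\le\mu-3\ell^{-1/4}.\tag{4.1}$$
Let $\kappa=1/\ell$, and write the $u$-gas as $\eta=\eta_1+\eta_2$, where $\eta_1$ and $\eta_2$ are independent gases of densities $u-\kappa$ and $\kappa$. We average over the thin gas $\eta_2$, setting
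$$g(\eta_1)=E\{f(\eta_1+\eta_2)\mid\eta_1\},\qquad Z(w)=g(\eta_1+w)-g(\eta_1)\in[0,1].$$
Let $\mathcal F_k$ be generated by the trajectories of $\eta_1$ up to time $kL$. Write $w^k$ for the restriction of $w$ to $[0,kL]$, and put $\epsilon_\ell=\exp(-\frac12\ell^{1/3})$.

LEMMA 6. *There is a $\delta=K\ell^{-1/2}$ with the following property. Let $0\le k<H/L$, and let $w$ have law $P_y$ and be independent of $\eta_1,\eta_2$. Let $w'$ agree with $w$ up to time $kL$ and continue independently afterward. Then*
$$E\{(Z(w')-Z(w))^+\mid\mathcal F_{k+1},w^{k+1},(w')^{k+1}\}\le\delta+X_k,\tag{4.2}$$
*where $X_k\ge0$ and $EX_k\le\epsilon_\ell$. Likewise, $E\{Z(w)\mid\mathcal F_0\}\le\delta+X$ with $X\ge0$ and $EX\le\epsilon_\ell$.*

PROOF. Let $\widetilde w$ agree with $w'$ from time $(k+2)L$ on. Before that time let it be an independent marked walk, run backward from $w'((k+2)L)$.

Put $\Lambda=w(kL)+\mathcal C(9L^2)$. Let $\sigma$ be the supremum of the durations of the confined chains of $\eta+w'$ which start in $\Lambda$ at time $(k+3)L$ and end by time $H$, with $\sigma=0$ if there are none.

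Let $G$ be the event that $w'$ stays within distance $3L$ of $w(kL)$ during $[kL,(k+3)L]$, and that the conclusion of Lemma 1 holds for $\eta$ with $s=3L$, shifted to the space–time point $(w(kL),kL)$. Then $P\{G^c\}\le e^{-KL}$.

Consider a confined chain of $\eta+w'$ on $[0,s]$, $s\le H$, which starts at the origin. If it does not use $w'$ during $[kL,(k+2)L]$, we can replace $w'$ by $w$ before this interval and by $\widetilde w$ after it. In this case $s\le\tau(\eta+w+\widetilde w)$.

If it does use $w'$ during that interval, then its initial part shows that $\tau(\eta+w)\ge kL$. If moreover $G$ occurs and $s\ge(k+3)L$, the chain is in $\Lambda$ at time $(k+3)L$. To see this, apply Lemma 1 to the part of the chain which follows its last use of $w'$ up to that time. So on $G$ we have $s\le\tau(\eta+w)+3L+\sigma$.

The function $f$ is nondecreasing and $1/N$-Lipschitz in $\tau$, with values in $[0,1]$. The two cases therefore give
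$$\begin{aligned}(f(\eta+w')-f(\eta+w))^+\le{}&[f(\eta+w+\widetilde w)-f(\eta+w)]\\&+\frac{3L+t}{N}+I[\sigma>t]+I[G^c].\end{aligned}\tag{4.3}$$
By Jensen's inequality it suffices to bound the conditional expectation of the right-hand side. Note that $(3L+t)/N\le4\ell^{-2}$.

For the first term, condition on $\eta_1$, $w$ and $(w')^{k+1}$, and let $x=w'((k+1)L)$. By (2.1), the law of $\widetilde w$ has density $\phi(v)=p_L(x,v((k+2)L))$ with respect to $\nu$. By the Mecke formula, the law of $\eta_2+\widetilde w$ has density $\kappa^{-1}\sum_{v\in\eta_2}\phi(v)$ with respect to the law of $\eta_2$. This density has mean 1 and variance
$$\kappa^{-1}\int\phi^2\,d\nu=\kappa^{-1}p_{2L}(0,0)\le K\ell L^{-1/2}=K\ell^{-1}.$$
So the two laws are within $K\ell^{-1/2}$ in total variation, and the first term has conditional expectation at most $K\ell^{-1/2}$.

To handle $\sigma$, consider the $\ell$-cells which meet $\mathcal C(2H^2)$. Let $G_1$ be the event that at time $(k+2)L$ each of them contains at most $(u+\ell^{-1/4})\ell^d$ particles of $\eta+w'$. Let $G_2$ be the event that no particle which is outside these cells at that time visits $\mathcal C(H^2)$ during $[(k+2)L,H]$. Then
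$$P\{G_1^c\}+P\{G_2^c\}\le K_1H^{2d}\exp(-K_2\ell^{1/2}).$$

Condition on all of $\eta,w,w'$ up to time $(k+2)L$, and suppose that $G_1$ occurs. By (4.1) we may apply Lemma 2(b), with a new $\mu$-gas, in all of these cells. If every pairing succeeds and $G_2$ occurs, the chains which define $\sigma$ correspond to chains of the new gas. The set $\Lambda$ is determined by the conditioning, and the new gas is stationary. Hence
$$P\{\sigma>t,\ G_2\mid\text{the past up to }(k+2)L\}\le|\Lambda\cap\mathbb Z^d|\,\theta(\mu,t)+KH^{2d}e^{-\ell^{1/3}}$$
on $G_1$. The first term on the right is at most $K\ell^{8d}\ell^{-8d-1}=K/\ell$.

We obtain (4.2) by taking for $X_k$ the sum of $KH^{2d}e^{-\ell^{1/3}}$ and the conditional probabilities of $G^c$, $G_1^c$ and $G_2^c$. Since $H\le\exp(2\ell^{1/4})$, we have $EX_k\le\epsilon_\ell$ for large $\ell$.

For the last assertion take $k=0$, and repeat the argument with $w$ omitted from all configurations. Then condition on $\mathcal F_0$. $\square$

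Now let $w$ have law $P_y$, write $Z=Z(w)$, and define
$$U_k=E\{Z\mid\mathcal F_k,w^k\},\qquad\overline U_k=E\{Z\mid\mathcal F_{k+1},w^k\},\qquad\Delta_k=U_{k+1}-\overline U_k.$$
The sequence $U_0,\overline U_0,U_1,\overline U_1,\dots,U_{H/L}=Z$ is a martingale with values in $[0,1]$. The $\Delta_k$ are those of its increments which are caused by the motion of $w$. Put
$$\Gamma(y)=EU_0^2+\sum_{0\le k<H/L}E\Delta_k^2 .$$
Orthogonality gives $\Gamma(y)\le EZ^2\le EZ$. The next lemma improves this by a small factor.

LEMMA 7. *For large $\ell$ and all $y$,*
$$\Gamma(y)\le6\sqrt\delta\,EZ+KH\epsilon_\ell/\sqrt\delta.\tag{4.4}$$

PROOF. By the last part of Lemma 6, $EU_0^2\le\delta EZ+\epsilon_\ell$.

Let $b=\sqrt\delta$, and let $k^*$ be the first $k$ with $\overline U_k\ge b$, with $k^*=\infty$ if there is none. By Doob's inequality, $P\{k^*<\infty\}\le EZ/b$. We treat the increments before and after $k^*$ separately. For each $k$ let $w'$ be as in Lemma 6, and write $Z'=Z(w')$.

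We have $\Delta_k=E\{Z-Z'\mid\mathcal F_{k+1},w^{k+1}\}$. Since $w$ and $w'$ are exchangeable, (4.2) gives $\Delta_k\le\delta+X_k'$ for some $X_k'\ge0$ with $EX_k'\le\epsilon_\ell$. As $\delta\le b/2$ for large $\ell$,
$$P\{\Delta_k>b\}\le2\epsilon_\ell/b.\tag{4.5}$$

Let $\psi(x)=x^2$ for $0\le x\le2b$, and $\psi(x)=4bx-4b^2$ for $x\ge2b$. This function is convex and continuously differentiable, and $0\le\psi(x)\le4bx$. For consecutive terms $x,x'$ of our martingale, the quantity
$$\psi(x')-\psi(x)-\psi'(x)(x'-x)$$
is nonnegative, and the expectations of these quantities add up to at most $E\psi(Z)\le4bEZ$. If $k<k^*$ and $\Delta_k\le b$, then $\overline U_k$ and $U_{k+1}$ both lie in $[0,2b]$, and the corresponding quantity equals $\Delta_k^2$. Together with (4.5) and $|\Delta_k|\le1$, this gives
$$E\sum_{k<k^*}\Delta_k^2\le4bEZ+2H\epsilon_\ell/b.\tag{4.6}$$

For the remaining increments let $Z_k=E\{Z\mid\eta_1,w^k\}$. By the independence of $\eta_1$ and $w$,
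$$\Delta_k=E\{Z_{k+1}-Z_k\mid\mathcal F_{k+1},w^{k+1}\}.$$
Fix $i$, let $\mathcal H_i$ be generated by $\mathcal F_{i+1}$ and $w^i$, and let $w'$ branch off at time $iL$. Jensen's inequality, the orthogonality of the increments of $Z_k$, and (4.2) give
$$\begin{aligned}E\Big\{\sum_{k\ge i}\Delta_k^2\,\Big|\,\mathcal H_i\Big\}&\le E\{(Z-Z_i)^2\mid\mathcal H_i\}=\tfrac12E\{(Z-Z')^2\mid\mathcal H_i\}\\&\le E\{(Z'-Z)^+\mid\mathcal H_i\}\le\delta+E\{X_i\mid\mathcal H_i\}.\end{aligned}$$
The event $\{k^*=i\}$ belongs to $\mathcal H_i$. Summing over $i$, we find
$$E\sum_{k\ge k^*}\Delta_k^2\le\delta P\{k^*<\infty\}+H\epsilon_\ell\le bEZ+H\epsilon_\ell.\tag{4.7}$$
Now add (4.6), (4.7) and the bound for $EU_0^2$. $\square$

PROPOSITION 8. *For large $\ell$, all $1\le j\le J$ and all $u$ satisfying (4.1),*
$$\operatorname{Var}f_j\le K\ell^{-1/4}a_j'(u)+\exp(-\ell^{1/4}).\tag{4.8}$$

PROOF. By (2.4), $a_j'(u)=\sum_yEZ(w)$, where $w$ has law $P_y$ in the $y$th term. Apply (2.3) to $\eta_2$, with $\eta_1$ fixed. Since $0\le f(\eta+w)-f(\eta)\le1$, this gives
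$$\operatorname{Var}f\le\kappa a_j'(u)+\operatorname{Var}g.\tag{4.9}$$

Decompose $\operatorname{Var}g$ along the filtration $\mathcal F_k$. By (2.3), applied to the Poisson process of initial positions,
$$\operatorname{Var}E\{g\mid\mathcal F_0\}\le(u-\kappa)\sum_yEU_0^2.$$

Given $\mathcal F_k$, the increments of the particles of $\eta_1$ during $(kL,(k+1)L]$ are independent. Apply the Efron–Stein inequality to $E\{g\mid\mathcal F_{k+1}\}$, and rewrite the resulting sum over particles by the Mecke formula. For the added particle $w$ we have $g(\eta_1+w)=g(\eta_1)+Z(w)$, and the first summand does not involve $w$. So the term belonging to $w$ is exactly $\Delta_k^2$, and
$$E\operatorname{Var}\big(E\{g\mid\mathcal F_{k+1}\}\,\big|\,\mathcal F_k\big)\le(u-\kappa)\sum_yE\Delta_k^2.$$
Altogether,
$$\operatorname{Var}g\le\mu_+\sum_y\Gamma(y).\tag{4.10}$$

For $y\in\mathcal C(2H^2)$ use Lemma 7. For the other $y$ use
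$$\Gamma(y)\le EZ\le P_y\{w\text{ visits }\mathcal C(H^2)\text{ by time }H\},$$
and note that these terms add up to at most $e^{-KH}$. The total error is at most $KH^{2d+1}\epsilon_\ell/\sqrt\delta+Ke^{-KH}$, which is less than $\exp(-\ell^{1/4})$ for large $\ell$. Since $\sqrt\delta\le K\ell^{-1/4}$, (4.8) follows from (4.9) and (4.10). $\square$

PROOF OF THEOREM 3. If $f_{j+1}>0$, then $f_j=1$. Hence $f_{j+1}\le f_j^2$, and Proposition 8 gives, for $j<J$,
$$a_{j+1}(u)\le a_j(u)^2+K\ell^{-1/4}a_j'(u)+\exp(-\ell^{1/4}).\tag{4.11}$$

Let $u_j=\mu-3\ell^{-1/4}-(j-1)\ell^{-1/5}$. For large $\ell$, all of $u_1,\dots,u_J$ satisfy (4.1), and $u_J\ge\mu-2\ell^{-1/10}$. Average (4.11) over $u\in[u_{j+1},u_j]$. As the $a_j$ are nondecreasing, we get
$$a_{j+1}(u_{j+1})\le\big[a_j(u_j)+K\ell^{-1/20}\big]a_j(u_j)+\exp(-\ell^{1/4}).$$
Since $a_j(u_j)\le\theta(\mu,t)\le\ell^{-8d-1}$, the factor in brackets is at most $1/2$ for large $\ell$. Therefore
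$$a_J(u_J)\le2^{-J}+2\exp(-\ell^{1/4}).$$

If there is a $B$-particle at time $H$, then either $f_J=1$ or some chain from the origin leaves $\mathcal C(H^2)$ by time $H$. By Lemma 1,
$$\theta(u_J,H)\le2^{-J}+2\exp(-\ell^{1/4})+e^{-KH}\le\exp(-\ell^{1/11})$$
for large $\ell$. Since $H\le t\ell^7$, this proves (1.3). $\square$

**5. Proof of Theorem 1.** Let $\mu<\mu_c(\lambda)$, and choose a finite $\mu_0\in(\mu,\mu_c(\lambda))$. There are densities above $\mu_0$ at which the infection dies out. By Theorem 2 there are thus arbitrarily large integers $t_0$ with
$$\theta(\mu_0,t_0)\le(\log t_0)^{-5(8d+1)}.$$
Take such a $t_0$, and define
$$m_0=\lceil(\log t_0)^4\rceil,\qquad m_{k+1}=m_k^2,\qquad t_{k+1}=t_km_k^7,\qquad\mu_{k+1}=\mu_k-2m_k^{-1/10}.$$
If $t_0$ is large, then all $\mu_k$ lie in $[\mu,\mu_0]$. Also $t_k\le t_0m_k^7$ and $t_0\le\exp(m_0^{1/4})$, from which $t_k\le\exp(m_k^{1/4})$ for all $k$. Finally, $\theta(\mu_0,t_0)\le m_0^{-8d-1}$.

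We can now apply Theorem 3 repeatedly, on the interval $[\mu,\mu_0]$ and with $\ell=m_k$. By induction,
$$\theta(\mu_{k+1},t_{k+1})\le\exp(-m_k^{1/11})\le m_{k+1}^{-8d-1},\qquad k\ge0.\tag{5.1}$$
If $t_{k+1}\le t\le t_{k+2}$, then $t\le t_0m_{k+2}^7=t_0m_k^{28}$. So (5.1) and monotonicity give
$$\theta(\mu,t)\le\exp\big(-(t/t_0)^{1/308}\big),\qquad t\ge t_1,$$
which implies (1.1).

Suppose that there is no $B$-particle at time $s$, and that the conclusion of Lemma 1 holds for this $s$. Then every particle which is ever infected starts in $\mathcal C(s^2)$. The number of particles starting there exceeds $2\mu(2s^2+1)^d$ with probability at most $e^{-Ks}$. Hence, for large $s$,
$$P\{\mathcal N>2\mu(2s^2+1)^d\}\le\exp(-s^{1/400})+2e^{-Ks},$$
and (1.2) follows.

For the last assertion, note that $\lambda_c(\cdot)$ is nondecreasing, and so is right-continuous outside a countable set. Let $\mu$ be a point of right-continuity and let $\lambda>\lambda_c(\mu)$. Then $\lambda>\lambda_c(\mu+\varepsilon)$ for some $\varepsilon>0$, so the infection dies out at density $\mu+\varepsilon$. Thus $\mu<\mu_c(\lambda)$, and (1.1) and (1.2) apply. $\square$
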